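# A short proof of the control of eigenfunctions on Anosov surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We reprove the Dyatlov–Jin–Nonnenmacher control estimate for surfaces with Anosov geodesic flow, including its logarithmic remainder. The proof uses neither the fractal uncertainty principle nor any quantum propagator. A commutator identity and a blow-up at scale $\sqrt h$ reduce the estimate to an easy case of Beurling's gap theorem, which we also prove.

## 1. Introduction

Let $(M,g)$ be a compact connected smooth Riemannian surface without boundary whose geodesic flow is Anosov. Put $P=-h^2\Delta$, and let $\mathrm{Op}_h$ be a standard semiclassical quantization. Unmarked norms are $L^2$ norms or $L^2$ operator norms.

**Theorem 1** ([DJN, Theorem 2]). *Let $a\in S^0(T^*M)$ with $a|_{S^*M}\not\equiv0$. There are $C,h_0>0$ such that for all $0<h<h_0$ and $u\in H^2(M)$,*
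$$\|u\|\le C\|\mathrm{Op}_h(a)u\|+\frac{C\log(1/h)}{h}\,\|(P-1)u\|.$$

As explained in [DJN], this implies uniform lower bounds for the mass of eigenfunctions on open sets, full support of all semiclassical measures, and observability of the Schrödinger equation from every nonempty open set.

**Previous proofs.** Dyatlov and Jin [DJ] proved Theorem 1 in constant curvature, using the fractal uncertainty principle of Bourgain and Dyatlov [BD]. That principle was proved with a Beurling–Malliavin multiplier, harmonic measure estimates and an induction on scales. Dyatlov, Jin and Nonnenmacher [DJN] proved the general case. Besides [BD], their proof uses:

- a decomposition into words of logarithmic length;
- Egorov's theorem up to the local Ehrenfest time;
- a long-time parametrix for Lagrangian states;
- an almost orthogonal decomposition into clusters;
- a normal form for the $C^{3/2}$ unstable foliation.

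I know of no other proof in variable curvature. The recent survey [N, §5.5] refers to these same two papers.

**What is new.** The proof below uses none of these ingredients. It argues by contradiction, in three steps.

1. We change time so that the flow expands at a constant rate. This transports the region where $u$ is small to a family of holes of any prescribed width $r$. The holes are compared with the original region through a coboundary $XG$, where $X$ generates the flow and $G=O(\log(1/r))$.
2. We take $r=k\sqrt h$ with $k$ fixed. The commutator of $P$ with the quantization of $G$ shows that $u$ is small on the holes. The size of $G$ accounts for the logarithm in the theorem.
3. We magnify $u$ by $h^{-1/2}$ around a well-chosen point of phase space. The stable and unstable foliations become linear. In the limit we obtain a nonzero tempered distribution with long gaps in its support and a gap in its spectrum, which is impossible.

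The constant $C$ comes from compactness and is not effective. I do not reprove two further results of [DJN]: the dependence of the constant on the control set (Theorem 4 there) and the decay of damped waves (Theorem 6 there).

**Borrowed ideas.** Playing forward holes against backward holes through an uncertainty principle is the strategy of [DJ]. The time change is Parry's synchronisation [Pa]; Rivière [R] used a related suspension for entropy bounds. Weyl quantization at scale $\sqrt h$ and logarithmic escape functions appear in [SZ, WZ], and Lemma 4 is a variant of their calculus. The choice of the blow-up point resembles the choice of "good cubes" in [JM], where the connection between [BD] and Beurling's gap condition is also noted.

## 2. Classical facts used

Let $\varphi_t$ be the geodesic flow on $S^*M$, with generator $X$ and Anosov splitting $\mathbb RX\oplus E_s\oplus E_u$. Fix a smooth metric on $S^*M$.

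**(D1)** The bundles $E_s,E_u$ are $C^1$. See [HP] for negative curvature. In general, the weak bundles are $C^1$ by [HK, Theorem 3.1], and one intersects them with the smooth contact distribution.

**(D2)** Every strong stable or unstable leaf is dense in $S^*M$ [A, Pl].

Write $C_b^\infty$ for the smooth functions whose derivatives of all orders, including zero, are bounded. A sequence converges *boundedly* if it is bounded in $C_b^\infty$ and converges locally uniformly with all derivatives. For $q\in C_b^\infty(\mathbb R^4_{y,\eta})$, let $q^W$ be its Weyl quantization with $h=1$. It acts on $\mathscr S(\mathbb R^2)$ and $\mathscr S'(\mathbb R^2)$. We write $D=-i\partial$.

**(W1)** (Calderón–Vaillancourt [M, Theorem 2.8.1].) For $A\in C_b^\infty(\mathbb R^6)$, the operator with kernel $\int e^{i(x-y)\cdot\xi}A(x,y,\xi)\,d\xi$ has norm at most $C\max_{|\alpha|\le n_0}\sup|\partial^\alpha A|$, with absolute constants $C,n_0$.

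**(W2)** We have $q^W\tilde q^{\,W}=(q\#\tilde q)^W$, where $\#$ commutes with translations. If $q_n\to q$ and $\tilde q_n\to\tilde q$ boundedly, then $q_n\#\tilde q_n\to q\#\tilde q$ boundedly, and $q_n^We\to q^We$ in $\mathscr S$ for every $e\in\mathscr S$ [H, §§18.5–18.6].

**(W3)** A linear symplectic change of variables in $q$ conjugates $q^W$ by an automorphism of $\mathscr S$ and $\mathscr S'$ that does not depend on $q$ [H, Theorem 18.5.9]. In particular, $q\#\tilde q=q\tilde q$ if $q,\tilde q$ are functions of the same real linear form, because this form can be taken to be $y_1$.

**(S)** Suppose that $h\to0$ along a sequence, $\|u_h\|=1$ and $\|(P-1)u_h\|\to0$. Along a subsequence, there is a probability measure $\mu$ on $S^*M$ such that $\langle Au_h,u_h\rangle\to\int\sigma(A)\,d\mu$ for every semiclassical pseudodifferential operator $A$ of order $0$ with $h$-independent principal symbol $\sigma(A)$ [Z, Chapters 5 and 14].

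**(L)** If $H\not\equiv0$ is bounded and continuous on the closed upper half-plane and holomorphic inside, then $\int_{\mathbb R}(1+x^2)^{-1}\log|H(x)|\,dx>-\infty$ [K, Chapter III].

## 3. Beurling's gap theorem

This is the only uncertainty principle we need. Both the statement and the argument are classical; see [K, Chapter VII].

**Lemma 2.** *Let $w\in\mathscr S'(\mathbb R)$ and $c,C>0$. Suppose that $\hat w$ vanishes on a nonempty open interval. Suppose also that, for each large integer $k$, $w$ vanishes on an open interval $I_k\subset[-Ck,Ck]$ of length $ck$. Then $w=0$.*

*Proof.* After a modulation, $\hat w$ vanishes near $0$. The distribution $w$ is a limit of Schwartz functions $\beta\cdot(w*\alpha)$, where $\alpha$ and $\hat\beta$ are smooth and supported close to $0$. These functions satisfy the same hypotheses with a smaller $c$. So we may assume that $w\in\mathscr S$, that $\hat w=0$ on $[-\delta,\delta]$, and that $\|\hat w\|_{L^1}\le2\pi$. Put
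$$w_\pm(z)=\frac1{2\pi}\int_{\pm\xi>\delta}e^{iz\xi}\hat w(\xi)\,d\xi,\qquad \pm\operatorname{Im}z\ge0 .$$
Then $|w_\pm(z)|\le e^{-\delta|\operatorname{Im}z|}$, and $w=w_++w_-$ on $\mathbb R$. By Morera's theorem, $w_+$ and $-w_-$ continue each other holomorphically across $I_k$.

For $x$ in the middle half of $I_k$, the sub-mean value inequality on the circle of radius $ck/5$ about $x$ gives
$$\log|w_\pm(x)|\le-\frac1{2\pi}\int_0^{2\pi}\frac{\delta ck}5|\sin t|\,dt=-c'k,\qquad c'>0.$$
A part of this middle half of length at least $ck/4$ lies in $\{ck/8\le|x|\le Ck\}$. Since $|w_\pm|\le1$,
$$\int_{|x|\ge ck/8}\frac{-\log|w_\pm(x)|}{1+x^2}\,dx\ge\frac{cc'k^2}{4(1+C^2k^2)} .$$
These tails do not tend to $0$, so the integrals over $\mathbb R$ diverge. By (L), $w_+=w_-=0$. ∎

## 4. Holes of a prescribed width

Put $E^+=\mathbb RX\oplus E_s$ and $E^-=\mathbb RX\oplus E_u$. For a fixed sign, call a family of real functions $f_r\in C^\infty(S^*M)$, defined for small $r>0$, *admissible* if, uniformly on $S^*M$,
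$$|\partial^\alpha f_r|\le C_\alpha r^{-|\alpha|}\quad\text{for all }\alpha,\qquad df_r|_{E^\pm}=o(1/r).$$

**Proposition 3.** *Let $b\in C^\infty(S^*M)$ with $b\ge0$ and $b\not\equiv0$, and fix a sign. There are a constant $C_0$ and an admissible family $F_r:S^*M\to[0,1]$ with the following properties.*

*(i) Every ball of radius $C_0r$ contains a point where $F_r=1$.*

*(ii) For every $\varepsilon>0$ there are smooth functions $G_r$ such that $G_r/\log(1/r)$ and $XG_r$ are admissible, and*
$$F_r\le XG_r+C_0b+\varepsilon .$$

*Proof.* We treat the sign $+$. For the other sign, apply the same argument to $\varphi_{-t}$ and change the sign of $G_r$. Put $T=\log(1/r)$.

*Step 1: the time change.* Let $J_t(\rho)=\|d\varphi_t|_{E_u(\rho)}\|$. Choose $t_0>0$ with $J_{t_0}>1$ everywhere, and put
$$\psi=t_0^{-1}\log J_{t_0}>0,\qquad \tau(\rho,t)=\int_0^t\psi(\varphi_{t'}\rho)\,dt' .$$
By (D1), $\psi\in C^1$. The identity $J_{t+t'}=J_t\cdot(J_{t'}\circ\varphi_t)$ gives
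$$\tau(\cdot,t)=\frac1{t_0}\int_0^{t_0}(\log J_{t+t'}-\log J_{t'})\,dt'=\log J_t+O(1).\tag{1}$$

Let $\Phi_s$ be the flow of the $C^1$ vector field $X/\psi$. Thus $\Phi_s\rho=\varphi_t\rho$ when $\tau(\rho,t)=s$. Implicit differentiation gives
$$d\Phi_s(v)=d\varphi_t(v)-\Big(\int_0^t d\psi(d\varphi_{t'}v)\,dt'\Big)\frac X\psi(\Phi_s\rho).$$
Let $s\ge0$ and $|v|=1$. If $v\in E_s$, this expression is bounded, by exponential contraction. It is also bounded for $v\in\mathbb RX$, because $\Phi_s$ preserves $X/\psi$. For $v\in E_u$ it is $O(e^s)$, by (1) and the bound $\int_0^te^{\tau(\rho,t')}dt'\le e^s/\min\psi$. So the functions $b_s=b\circ\Phi_s$, $s\ge0$, satisfy
$$|db_s|\le Ce^s,\qquad \big|db_s|_{E^+}\big|\le C,\qquad Xb_s=\psi\,\partial_sb_s .\tag{2}$$

*Step 2: there is a hole near every point.* Let $\Omega=\{b>\frac12\max b\}$. By (D2) and compactness, there is $L_0$ such that every unstable arc of length $L_0$ meets $\Omega$.

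Given $\rho$, choose $t$ with $\tau(\rho,t)=T$. Let $\gamma$ be the unstable arc of length $L_0$ centred at $\varphi_t\rho$. For $\rho'\in\varphi_{-t}\gamma$ and $0\le t'\le t$, we have $d(\varphi_{t'}\rho,\varphi_{t'}\rho')\le Ce^{-\lambda(t-t')}$ with a fixed $\lambda>0$. Since $\psi$ is Lipschitz,
$$|\tau(\rho',t)-T|\le L-1$$
for a constant $L$ independent of $\rho,\rho',r$. By (1), the arc $\varphi_{-t}\gamma$ therefore has length $O(r)$. It contains a point $\rho'$ with $\varphi_t\rho'\in\Omega$. Thus
$$d(\rho,\rho')\le Cr,\qquad b_s(\rho')>\tfrac12\max b\quad\text{for some }s\text{ with }|s-T|\le L-1.\tag{3}$$

*Step 3: a $C^1$ solution.* For $T>L$ define
$$F^0=\psi\int_{T-L}^{T+L}b_s\,ds,\qquad G^0=\int_{T-L}^{T+L}\int_0^\sigma b_s\,ds\,d\sigma .$$
By (2),
$$XG^0=F^0-2L\psi b.\tag{4}$$
The functions $F^0\ge0$ and $XG^0$ are bounded uniformly in $r$. Again by (2), each $f\in\{F^0,G^0,XG^0\}$ satisfies
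$$|f|+\big|df|_{E^+}\big|\le CT,\qquad |df|\le C/r.\tag{5}$$
Since $|\partial_sb_s|\le C$, (3) gives a constant $c>0$ such that every ball of radius $Cr$ contains a point where $F^0\ge4c$.

*Step 4: smoothing.* Take a finite smooth partition of unity $(\chi_i)$ subordinate to charts in which $X=\partial_1$. For $f$ as in (5) and $0<\delta\le1$, let $f_i$ be the convolution of $f$, in the $i$th chart, with a standard mollifier of radius $\delta r$. Near $\operatorname{supp}\chi_i$,
$$|f_i-f|\le C\delta,\qquad |\partial^\alpha f_i|\le C_{\alpha,\delta}\,r^{-|\alpha|}\ \ (|\alpha|\ge1),\qquad df_i|_{E^+}=o(1/r).\tag{6}$$
The last bound follows from (5) and the continuity of $E^+$.

Put $\tilde f=\sum\chi_if_i$. Convolution commutes with $X$, and $\sum X\chi_i=0$. Hence
$$X\widetilde{G^0}=\widetilde{XG^0}+\sum_i(X\chi_i)\,G^0_i=XG^0+O(\delta).\tag{7}$$
Since $T=o(1/r)$, (5)–(7) and the product rule show that $\widetilde{F^0}$, $\widetilde{G^0}/T$ and $X\widetilde{G^0}$ are admissible for each fixed $\delta$.

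Fix one value of $\delta$ for which $|\widetilde{F^0}-F^0|\le c$. Put $F_r=\Theta(\widetilde{F^0}/c)$, where $\Theta:\mathbb R\to[0,1]$ is smooth, vanishes on $(-\infty,2]$ and equals $1$ on $[3,\infty)$. This family is admissible, satisfies (i), and obeys $F_r\le F^0/c$.

Given $\varepsilon$, put $G_r=\widetilde{G^0}/c$, now using a value of $\delta$ that is small in terms of $\varepsilon$. Then (4) and (7) give (ii). ∎

## 5. Weyl quantization at scale $\sqrt h$

Let $S_{1/2}$ be the class of real $h$-dependent smooth functions $f$, supported in an $h$-independent compact subset of $T^*M\setminus0$, such that
$$|\partial^\alpha f|\le C_\alpha h^{-|\alpha|/2}\quad\text{for all }\alpha.\tag{8}$$

For an amplitude $A(x,y,\xi)$ on $\mathbb R^6$, let $I(A)$ be the operator with kernel
$$(2\pi h)^{-2}\int e^{i(x-y)\cdot\xi/h}A(x,y,\xi)\,d\xi .$$
If $A$ satisfies (8), then integration by parts, rescaling by $\sqrt h$ and (W1) give
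$$I\big((x-y)^\alpha A\big)=I\big((-hD_\xi)^\alpha A\big)=O(h^{|\alpha|/2})\tag{9}$$
in operator norm. In particular, $I(A)=O(h^\infty)$ if $A$ vanishes for $|x-y|$ less than a fixed positive constant. Write $m=(x+y)/2$ and $f^w=I(f(m,\xi))$.

In a chart $\kappa$, we identify $L^2(d\mathrm{vol}_g)$ with $L^2(dx)$ by multiplying by $(\det g)^{1/4}$. For $f\in S_{1/2}$ supported over a fixed compact subset of the chart, put $\mathrm{Op}^w_\kappa(f)=\chi f^w\chi$. Here $\chi(x)$ is a real cutoff supported in the chart and equal to $1$ near that subset. By the remark after (9), such cutoffs, and cutoffs to a neighbourhood of $x=y$, only produce $O(h^\infty)$ errors. We omit them from the computations.

Fix a finite partition of unity $(\chi_i)$ on $M$ subordinate to charts $\kappa_i$, and define
$$\mathrm{Op}^w(f)=\sum_i\mathrm{Op}^w_{\kappa_i}(\chi_if).$$
This operator is self-adjoint and has norm $O(1)$. If $f$ is independent of $h$, it is an ordinary semiclassical operator with principal symbol $f$. Let $p=|\xi|_g^2$.

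**Lemma 4.** *Let $f\in S_{1/2}$.*

*(a) If $f$ is supported over a fixed compact subset of a chart $\kappa$, then $\mathrm{Op}^w(f)=\mathrm{Op}_\kappa^w(f)+O(h^{1/2})$.*

*(b) If also $H_pf\in S_{1/2}$, then $\frac ih[P,\mathrm{Op}^w(f)]=\mathrm{Op}^w(H_pf)+O(h^{1/2})$.*

*Proof.* (a) It suffices to compare two charts, with transition map $\gamma$. Near the diagonal write
$$\gamma(x)-\gamma(y)=B(x,y)(x-y),\qquad B(x,y)=\int_0^1\gamma'(y+t(x-y))\,dt.$$
After a linear change of the frequency variable, the unitary pullback of $f^w$ by $\gamma$ has amplitude $j\cdot(f\circ Z)$, where
$$j=\frac{|\det\gamma'(x)\det\gamma'(y)|^{1/2}}{|\det B|},\qquad Z=\Big(\frac{\gamma(x)+\gamma(y)}2,\ (B^{\mathsf T})^{-1}\xi\Big).$$
Both $j$ and $Z$ are symmetric in $x,y$. So they differ from their values at $(m,m,\xi)$ by terms of second order in $x-y$. Those values are $1$ and $Z_0=(\gamma(m),(\gamma'(m)^{\mathsf T})^{-1}\xi)$. By Taylor's formula,
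$$j\cdot(f\circ Z)-f\circ Z_0=h^{-1/2}\sum_{|\alpha|=2}(x-y)^\alpha A_\alpha ,$$
where each $A_\alpha$ satisfies (8). By (9), this difference contributes $O(h^{1/2})$. Finally, $f\circ Z_0$ is the Weyl amplitude of $f$ in the new chart.

(b) Each $H_p(\chi_if)$ lies in $S_{1/2}$. By (a), we may therefore work in one chart. There $P=h^2D_ig^{ij}D_j+h^2V$ with $V$ smooth, and repeated indices are summed. The term $h^2V$ contributes $O(h^2)$ to $[P,f^w]$. Apart from it, $Pf^w$ has amplitude
$$g^{ij}(x)\big(\xi_i\xi_jf+h\xi_iD_jf+\tfrac{h^2}4D_iD_jf\big)+h(D_ig^{ij})(x)\big(\xi_jf+\tfrac h2D_jf\big),$$
where $f$ and its position derivatives are evaluated at $(m,\xi)$. For $f^wP$, replace $x$ by $y$ in the coefficients and change the signs of the explicit factors $\xi_i,\xi_j$.

Subtract, and expand the coefficients about $m$. Their differences are odd in $x-y$ and their sums are even. By (9), each factor of $x-y$ gains $h^{1/2}$, while each derivative of $f$ loses $h^{1/2}$. So, modulo $O(h^{3/2})$, the commutator $[P,f^w]$ has amplitude
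$$(x-y)\cdot(\partial_xp)f+h\,\partial_\xi p\cdot D_xf+h\,(D_\xi\cdot\partial_xp)f ,$$
with $p$ and $f$ evaluated at $(m,\xi)$. By the identity in (9), the first term can be replaced by $-hD_\xi\cdot((\partial_xp)f)$. The sum is then $\frac hiH_pf$. ∎

In $S_{1/2}$ the symbol of a product is in general far from the product of the symbols. However, our symbols vary rapidly in only one direction.

Let $\mathcal E^\pm$ be the hyperplane field on $T^*M\setminus0$ obtained by pulling back $E^\pm$ under the radial projection to $S^*M$. Define the algebras
$$\mathcal A^\pm=\{f\in S_{1/2}:\ df|_{\mathcal E^\pm}=o(h^{-1/2})\text{ uniformly}\}.$$
They contain all $h$-independent real functions in $C_c^\infty(T^*M\setminus0)$.

For $f$ supported over a chart and $z\in\mathbb R^4$, write $f_{[z]}(\zeta)=f(z+\sqrt h\,\zeta)$. The Arzelà–Ascoli theorem and the continuity of $\mathcal E^\pm$ give the following property.

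**(B)** If $f\in\mathcal A^\pm$ and $z_h$ converges to a point $z$ of $T^*M\setminus0$ over the chart, then a subsequence of $f_{[z_h]}$ converges boundedly. The limit has the form $V\circ\ell$, where $V\in C_b^\infty(\mathbb R)$ and $\ell$ is a linear form with kernel $\mathcal E^\pm(z)$.

**Lemma 5.** *Fix a sign, and let $f,\tilde f\in\mathcal A^\pm$.*

*(a) $\mathrm{Op}^w(f)\,\mathrm{Op}^w(\tilde f)=\mathrm{Op}^w(f\tilde f)+o(1)$.*

*(b) If $f\ge0$, then $\mathrm{Op}^w(f)\ge-o(1)$.*

*Proof.* (a) By a partition of unity, we may assume that $f$ and $\tilde f$ are supported over small compact subsets of $M$. If these sets are disjoint, both sides are $o(1)$. Otherwise they lie in one chart, which we may use by Lemma 4(a).

By (W1) and rescaling, it suffices to show that for every $\alpha$,
$$\sup_{z\in\mathbb R^4}\big|\partial^\alpha\big(f_{[z]}\#\tilde f_{[z]}-f_{[z]}\tilde f_{[z]}\big)(0)\big|\to0 .$$
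Take any sequence $h\to0$ and any points $z_h$. Along a subsequence, $f_{[z_h]}$ and $\tilde f_{[z_h]}$ converge boundedly to functions of the same linear form. This follows from (B), unless $z_h$ stays away from the supports, in which case both limits are zero. By (W2) and (W3), the expression inside the supremum, evaluated at $z_h$, tends to $0$ along this subsequence. This proves the claim.

(b) For $\varepsilon>0$, the function $f_\varepsilon=\sqrt{f+\varepsilon^2}-\varepsilon$ lies in $\mathcal A^\pm$. By (a),
$$\mathrm{Op}^w(f)=(\mathrm{Op}^w(f_\varepsilon)+\varepsilon)^2-\varepsilon^2+o(1)\ge-\varepsilon^2-o(1).\qquad∎$$

## 6. Proof of Theorem 1

Suppose that the theorem is false. Then there are a sequence $h\to0$ and functions $u=u_h\in H^2(M)$ with
$$\|u\|=1,\qquad\|\mathrm{Op}_h(a)u\|\to0,\qquad\|(P-1)u\|=o\big(h/\log(1/h)\big).\tag{10}$$
We pass to subsequences freely. Let $\mu$ be the measure from (S), and put $b=|a|^2|_{S^*M}$. Then $\int b\,d\mu=0$.

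Fix $\rho_*\in\operatorname{supp}\mu$ and a chart around its base point. Choose $\beta\in C_c^\infty(T^*M\setminus0;[0,1])$, supported over this chart and equal to $1$ near a compact neighbourhood $K$ of $\rho_*$. Extend functions on $S^*M$ to be homogeneous of degree $0$. With $F_r^\pm$ from Proposition 3, put
$$f_k^\pm=\beta\,F^\pm_{k\sqrt h}\in\mathcal A^\pm,\qquad k=1,2,\dots$$

### Step 1: $u$ is small on the holes

We claim that for each fixed $k$ and each sign,
$$\|\mathrm{Op}^w(f_k^\pm)u\|\to0.\tag{11}$$

Choose a function $\theta\in C_c^\infty(T^*M\setminus0;[0,1])$ of $|\xi|_g$ alone, equal to $1$ on $\operatorname{supp}\beta$. Fix $\varepsilon>0$, take $G=G_{k\sqrt h}$ from Proposition 3(ii), and put $Q=\theta G/(2|\xi|_g)$. Then
$$Q/\log(1/h)\in S_{1/2},\qquad H_pQ=\theta\,XG\in\mathcal A^\pm .$$
Apply Lemma 4(b) to $Q/\log(1/h)$. Together with (10), it gives
$$|\langle\mathrm{Op}^w(\theta XG)u,u\rangle|\le\frac2h\,\|\mathrm{Op}^w(Q)\|\,\|(P-1)u\|+O\big(h^{1/2}\log(1/h)\big)\to0 .$$
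Proposition 3(ii) also gives $(f_k^\pm)^2\le\theta XG+C_0\theta b+\varepsilon\theta$, and every term here lies in $\mathcal A^\pm$. By Lemma 5 and (S),
$$\limsup_{h\to0}\|\mathrm{Op}^w(f_k^\pm)u\|^2\le C_0\int b\,d\mu+\varepsilon=\varepsilon .$$
Since $f_k^\pm$ does not depend on $\varepsilon$, this proves (11).

Now let $v\in L^2(\mathbb R^2)$ represent $\chi u$ in the chart, where $0\le\chi\le1$ is a cutoff equal to $1$ near the projection of $\operatorname{supp}\beta$. By (11) and Lemma 4(a), $\|(f_k^\pm)^wv\|\to0$ for each $k$. So we can choose integers $N=N_h\to\infty$ so slowly that
$$N\sum_{k\le N,\ \pm}\|(f_k^\pm)^wv\|^2\le1.\tag{12}$$

### Step 2: choosing the blow-up point

For $z=(x,\xi)\in\mathbb R^4$, define a unitary operator on $L^2(\mathbb R^2)$ by
$$U_zv(y)=h^{1/2}e^{-i\xi\cdot y/\sqrt h}\,v(x+\sqrt h\,y).$$
It satisfies $U_zf^w=(f_{[z]})^WU_z$. Put $d\nu=(2\pi h)^{-2}dz$. Plancherel's theorem in $\xi$ gives
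$$\int|\langle U_zv',e\rangle|^2\,d\nu(z)=\|v'\|^2\|e\|^2\qquad\text{for all }v',e\in L^2.\tag{13}$$

The harmonic oscillator $\Lambda=|y|^2+|D_y|^2$ has eigenvalues $2n$ with multiplicity $n$, for $n\ge1$. Hence $\Lambda^{-2}$ is Hilbert–Schmidt. Put $\|w\|_*=\|\Lambda^{-2}w\|$. Summing (13) over an eigenbasis of $\Lambda$ gives $\int\|U_zv'\|_*^2\,d\nu=C\|v'\|^2$. By (12), the function
$$R(z)=\|U_zv\|_*^2+N\sum_{k\le N,\ \pm}\|U_z(f_k^\pm)^wv\|_*^2$$
therefore satisfies $\int R\,d\nu\le2C$.

Let $e_0=\pi^{-1/2}e^{-|y|^2/2}$. Choose a smooth function $\omega$ with $0\le\omega\le\mathbf 1_K$ and $\omega(\rho_*)>0$. The Wigner function of $U_z^{-1}e_0$ is $\Gamma_h(\cdot-z)$, where $\Gamma_h(z)=(\pi h)^{-2}e^{-|z|^2/h}$. Hence
$$\int\omega(z)|\langle U_zv,e_0\rangle|^2\,d\nu=\langle(\omega*\Gamma_h)^wv,v\rangle=\langle\omega^wv,v\rangle+O(h)\to\int\omega\,d\mu>0 .$$
Comparing this integral with $\int R\,d\nu$, we find a constant $C_1$ and, for small $h$, points $z_h\in K$ such that
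$$R(z_h)<C_1|\langle U_{z_h}v,e_0\rangle|^2 .$$
In particular the right side is nonzero. Put $w_h=U_{z_h}v/\langle U_{z_h}v,e_0\rangle$ and $q^\pm_{k,h}=(f_k^\pm)_{[z_h]}$. Then, for each fixed $k$,
$$\langle w_h,e_0\rangle=1,\qquad\|w_h\|_*^2\le C_1,\qquad\|(q_{k,h}^\pm)^Ww_h\|_*\to0.\tag{14}$$

### Step 3: passing to the limit

By (14), (B) and a diagonal argument, we may assume the following:

- $z_h\to z_\infty\in K$;
- $\Lambda^{-2}w_h$ converges weakly in $L^2$, so that $w_h\to w$ in $\mathscr S'(\mathbb R^2)$;
- for all $k$, $q_{k,h}^\pm\to q_k^\pm=V_k^\pm\circ\ell_\pm$ boundedly, where $\ell_\pm$ are fixed linear forms with kernels $\mathcal E^\pm(z_\infty)$.

We have $w\ne0$, because $\langle w,e_0\rangle=1$. For $e\in\mathscr S$, (W2) and (14) give
$$\langle w,(q_k^\pm)^We\rangle=\lim\big\langle\Lambda^{-2}w_h,\Lambda^2(q_{k,h}^\pm)^We\big\rangle=\lim\big\langle(q_{k,h}^\pm)^Ww_h,e\big\rangle=0 .$$
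Thus $(q_k^\pm)^Ww=0$.

The plane $\ker\ell_+\cap\ker\ell_-$ is spanned by $\xi\cdot\partial_\xi$ and $H_p$ at $z_\infty$. It is symplectic, because $\xi\cdot\partial_\xi p=2p\ne0$. Its symplectic complement, spanned by $H_{\ell_+}$ and $H_{\ell_-}$, is then symplectic too. So $\{\ell_+,\ell_-\}\ne0$. After rescaling $\ell_-$ and applying (W3), we may assume that $\ell_+=y_1$ and $\ell_-=\eta_1$. Then
$$w\neq0,\qquad V_k^+(y_1)\,w=0,\qquad V_k^-(D_{y_1})\,w=0\qquad(k\ge1).\tag{15}$$

Recall that $\beta=1$ near $K$. By Proposition 3(i), for small $h$ the function $q_{k,h}^\pm$ equals $1$ at some point of the ball $\{|\zeta|\le Ck\}$. The bound $|dF_r^\pm|\le C/r$ gives $|\nabla q_k^\pm|\le C/k$. Both constants are independent of $k$. Hence there are points $t_k^\pm$ with
$$V_k^\pm(t_k^\pm)=1,\qquad|t_k^\pm|\le Ck,\qquad|(V_k^\pm)'|\le C/k .$$
So $V_k^\pm>0$ on an open interval $I_k^\pm\subset[-C'k,C'k]$ of length $ck$, with $c,C'>0$ independent of $k$.

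Finally, pair $w$ in the variable $y_2$ with an arbitrary function in $\mathscr S(\mathbb R)$. By (15), the resulting tempered distribution in $y_1$ vanishes on every $I_k^+$, and its Fourier transform vanishes on $I_1^-$. By Lemma 2, it is zero. Tensor products span a dense subspace of $\mathscr S(\mathbb R^2)$, so $w=0$. This contradicts (15) and proves Theorem 1. ∎
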